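\documentclass[12pt]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{step}{Step}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}_{f}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\UU}{{\rm U}}
\newcommand{\SU}{{\rm SU}}

\begin{document}

\title{Zero-cycles over cusps and CM points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
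We prove that on a Siegel modular variety of genus at least $7$ and any level,
every point isogenous to a power of a CM elliptic curve has the same class as the cusps
in the integral Chow group of a toroidal compactification.
More generally, if an abelian variety contains the seventh power of a CM elliptic curve up to isogeny,
then its whole Hecke orbit has a single Chow class,
which is the class of the cusps when the simple factors have dimension at most $5$.
This confirms the Beilinson-Bloch conjecture on an analytically dense set of points,
and gives a dense union of constant cycle subvarieties.
We also extend the Manin-Drinfeld theorem to the entire Baily-Borel boundary
for orthogonal modular varieties and for Siegel modular varieties of genus at most $6$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

By the theorem of Manin and Drinfeld \cite{Manin}, \cite{Dr},
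the cusps of a congruence modular curve have the same class modulo torsion.
Ma \cite{Ma1}, \cite{Ma2} extended this to higher dimension.
He showed in \cite{Ma2} that, for most classical modular varieties,
the points of a toroidal compactification $X^{tor}$ over the $0$-dimensional cusps define a single class
\begin{equation*}
o\in \CH_{0}(X^{tor}).
\end{equation*}
For a few Hilbert modular surfaces of $K3$ type he identified $o$ with the Beauville-Voisin class \cite{BV},
and deduced that certain special $0$-cycles in the interior are multiples of $o$.

Which other points have class $o$?
For Siegel modular varieties of genus $>1$ the Albanese variety is trivial,
so the conjecture of Beilinson and Bloch \cite{Be} predicts that all $\overline{\Q}$-points do
(cf.~\cite{BRZ} for the orthogonal case).
Little is known about this conjecture for varieties with holomorphic forms of degree $>1$;
see \cite{GL} for partial results on abelian surfaces.
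At high level a modular variety contains no rational curve, and $X^{tor}$ has many canonical forms,
so that $\CH_{0}(X^{tor})$ is infinite-dimensional \cite{Ro1}.
In this paper we show that nevertheless the class $o$ is attained on a dense subset of the interior.

Let $\Lambda$ be a symplectic lattice of rank $2g>2$, let $\Gamma$ be any finite-index subgroup of $\Sp(\Lambda)$,
and let $Y=\Gamma\backslash\D$ be the associated Siegel modular variety over $\C$.
A point $P\in Y$ determines an abelian variety $A_{P}$.
The \textit{Hecke orbit} of $P$ is the image in $Y$ of the $\Sp(\Lambda_{\Q})$-orbit of a lift of $P$ to $\D$.
We prove the following.

\begin{theorem}\label{main}
Let $X^{tor}$ be a projective toroidal compactification of a Siegel modular variety $Y$ of genus $g\geq 7$.
Let $P\in Y$ be a point such that $A_{P}$ has an abelian subvariety isogenous to $E^{7}$
for some elliptic curve $E$ with complex multiplication.
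\begin{enumerate}
\item We have $[P]=[Q]$ in the integral Chow group $\CH_{0}(X^{tor})$
for every point $Q$ in the Hecke orbit of $P$.
\item If every simple factor of $A_{P}$ has dimension at most $5$, then $[P]=o$.
In particular, $[P]=o$ whenever $A_{P}$ is isogenous to $E^{g}$.
\end{enumerate}
\end{theorem}

The theorem concerns individual points, with no averaging over Galois orbits
and no condition on the level, the polarization or the CM field of $E$.
The other factors of $A_{P}$ need not have complex multiplication, nor be defined over $\overline{\Q}$.
Letting them vary, we obtain constant cycle subvarieties in the sense of \cite{Hu}.

\begin{corollary}\label{cor: dense}
For $g\geq 8$, $Y$ contains special subvarieties of dimension at least $\max(1, 3g-24)$
all of whose complex points have class $o$.
Their union is dense in $Y$ for the analytic topology.
\end{corollary}

On the way we extend the Manin-Drinfeld theorem to points on cusps of positive dimension.
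Let $X^{bb}$ be the Baily-Borel compactification.
Hecke orbits in $X^{bb}$ are defined as above, using the rational boundary components.

\begin{theorem}\label{thm: boundary}
Let $P, Q\in X^{bb}-Y$. Then $[P]=[Q]$ in $\CH_{0}(X^{bb})$ in each of the following cases.
\begin{enumerate}
\item $Y$ is a Siegel modular variety of genus $g\geq 2$, and $P, Q$ are in the same Hecke orbit.
\item $Y$ is a Siegel modular variety of genus $2\leq g\leq 6$.
\item $Y$ is an orthogonal modular variety attached to a lattice of signature $(2, n)$ with $n\geq 3$.
\end{enumerate}
\end{theorem}

The results of \cite{Ma1}, \cite{Ma2} concern the fundamental classes of the finitely many cusps
and the points over the $0$-dimensional ones.
In (2) and (3) the whole boundary is a constant cycle subvariety.
We do not prove the Beilinson-Bloch conjecture for all CM points; see \S \ref{ssec: remarks}.

The proof of Theorem \ref{main} has four parts.
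We first show that the classes of suitable boundary points are invariant under two subgroups
which generate $\Sp(\Lambda_{\Q})$.
Next, the modularity of Kudla's generating series shows that
a torus orbit of CM points on a product of two modular curves is equivalent to a boundary cycle.
This gives Theorem \ref{main} on average over many small torus orbits.
We then remove the average by a nonvanishing theorem for torus periods on the definite unitary group
stabilizing the CM point; here we need the exponent $7$.
Finally we move the CM point along a $p$-adic tree and find that its class satisfies two incompatible linear recurrences.

Several ideas come from earlier work.
Applying the Manin-Drinfeld theorem to the product of a cusp and a modular curve is due to Ma \cite{Ma1},
and so is the passage to integral coefficients \cite{Ma2}.
The sign obstruction in \S \ref{sec: product} is the one known for Yoshida lifts \cite{Rob}.
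We recall that a vanishing of this kind for Heegner points, based on Kudla's modularity,
has been discussed by Wei Zhang in lectures.
We know of no written account, and claim no novelty for the strategy of that section.
The use of Ratner's theorem in \S \ref{sec: unitary} follows Vatsal and Cornut \cite{Va}, \cite{Co}, \cite{CV}.

We treat boundary points and prove Theorem \ref{thm: boundary} in \S \ref{sec: boundary}.
Products of modular curves are studied in \S \ref{sec: product},
and definite unitary groups in \S \ref{sec: unitary}.
Theorem \ref{main} is proved in \S \ref{sec: CM}.
Throughout, $\A$ is the ring of finite adeles of $\Q$.

\section{Boundary points}\label{sec: boundary}

\subsection{Siegel modular varieties}\label{ssec: recall}

Let $V$ be a symplectic space over $\Q$ of dimension $2g\geq 2$, and $\Sp(V)$ its group of rational isometries.
The Siegel domain $\D(V)$ is the set of positive complex structures on $V_{\R}$.
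A point $z\in \D(V)$ gives an abelian variety $A_{z}$ up to isogeny.
An orthogonal splitting $V=V'\oplus V''$ gives an embedding
\begin{equation}\label{eqn: product}
\D(V')\times \D(V'')\hookrightarrow \D(V),
\end{equation}
and an abelian subvariety of $A_{z}$ gives a splitting with $z$ in the image.

It is convenient to work with the dual of the Chow group, at all levels at once.

\begin{definition}
Let $\D$ be a product of Siegel domains.
A function $F\colon \D\to \C$ is a \textit{Chow function} if there are
a neat congruence group $\Gamma$, a smooth projective compactification $X$ of $\Gamma\backslash\D$,
and a homomorphism $\lambda\colon \CH_{0}(X)\to \C$ such that $F(z)=\lambda([z])$.
\end{definition}

The points of a dense Zariski open set generate $\CH_{0}(X)$.
Hence $F$ determines $\lambda$, and we may evaluate $F$ on any $0$-cycle of $X$.
A rational map $f$ between smooth projective varieties induces a map on $\CH_{0}$
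sending $[P]$ to $[f(P)]$ wherever $f$ is defined.
Therefore the choice of $X$ is irrelevant, we may shrink $\Gamma$,
and Chow functions pull back to Chow functions under \eqref{eqn: product} and under diagonal embeddings.
Fixing a $0$-cycle in one factor of a product gives a Chow function of the other factors.

Let $\mathcal{F}(V)$ be the space of Chow functions on $\D(V)$,
with the action $(\gamma F)(z)=F(\gamma^{-1}z)$ of $\Sp(V)$.
Each $F$ is fixed by a congruence subgroup.
By strong approximation, the action extends uniquely to a smooth action of $\Sp(V)(\A)$.
The same holds for products, and the pullbacks above are equivariant for the adelic groups.

We write $F(o)$ for the value of $F$ at a point over a $0$-dimensional cusp.
It does not depend on the point, by the Manin-Drinfeld theorem if $g=1$ and by \cite{Ma2} if $g>1$.
In particular $(\gamma F)(o)=F(o)$.
For $z\in \D(V')$, we denote by $(z, o)$ the image of the $0$-cycle $z\times o$
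under the rational map to $X^{tor}$ induced by \eqref{eqn: product}.
The map \eqref{eqn: product} extends to a morphism of Baily-Borel compactifications.
Resolving the rational map, we see that $(z, o)$ is the class of a point of $X^{tor}$
over the boundary point of $X^{bb}$ given by $z$ and a $0$-dimensional cusp of $\D(V'')$.
For the same reason $F(o, o)=F(o)$.

The following reduction is taken from \cite{Ma2}.

\begin{lemma}\label{lem: integral}
Let $g\geq 2$. Let each of $\xi, \xi'$ be a point of $\D(V)$, or $o$, or a class $(z, o)$ for some splitting of $V$.
If $F(\xi)=F(\xi')$ for all $F\in \mathcal{F}(V)$, then $\xi=\xi'$ in $\CH_{0}(X^{tor})$
for every arithmetic group $\Gamma$ and every projective toroidal compactification $X^{tor}$.
\end{lemma}

\begin{proof}
There is a morphism $X\to X^{tor}$ from a smooth projective toroidal compactification $X$
for a neat congruence subgroup of $\Gamma$.
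The class $\xi-\xi'\in \CH_{0}(X)$ is killed by every homomorphism to $\C$, so it is torsion.
The Albanese variety of $X$ is trivial (\cite{Ma2} Proposition 2.1),
hence $\CH_{0}(X)$ is torsion-free by Roitman's theorem \cite{Ro2}.
Now push forward to $X^{tor}$.
\end{proof}

\subsection{Hecke invariance}\label{ssec: invariance}

\begin{proposition}\label{prop: invariance}
Let $V=V'\oplus V''$ with $V', V''\neq 0$.
For all $F\in \mathcal{F}(V)$, $z\in \D(V')$ and $\gamma\in \Sp(V)$, we have
\begin{equation*}
(\gamma F)(z, o)=F(z, o).
\end{equation*}
In particular, the Chow function $z\mapsto F(z, o)$ is $\Sp(V')$-invariant.
\end{proposition}

\begin{proof}
If $\dim V''>2$, write $V''=V_{1}\oplus V_{2}$ with $\dim V_{2}=2$.
Then $F(z, o)$ is the value at $(z, o)$ of the Chow function $y\mapsto F(y, o)$ on $\D(V'\oplus V_{1})$.
So we may assume $\dim V''=2$.

The elements $\gamma$ for which the equality holds for all $F$ and $z$ form a subgroup $G_{0}$ of $\Sp(V)$.
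By the Manin-Drinfeld theorem, $G_{0}$ contains $\Sp(V'')$.
Let $I\subset V''$ be a line and $W(I)$ the unipotent radical of its stabilizer in $\Sp(V)$.
We claim that $W(I)\subset G_{0}$.
In suitable coordinates, an element $u\in W(I)$ acts on $\D(V')\times \HH$ by
\begin{equation*}
\begin{pmatrix} z & 0 \\ 0 & \tau \end{pmatrix} \mapsto
\begin{pmatrix} z & za+b \\ {}^{t}(za+b) & \tau+c(z) \end{pmatrix},
\qquad a, b\in \Q^{g-1}.
\end{equation*}
Suppose $F$ comes from the principal level $N\geq 3$.
The values $F(z, o)$ and $(u^{-1}F)(z, o)$ are the values of $F$
at the limits in $X^{tor}$ of these two matrices as $\tau\to i\infty$.
The partial compactification at $I$ adds the divisor $e^{2\pi i\tau/N}=0$,
whose fiber over $z$ gives the abelian variety
\begin{equation*}
\C^{g-1}/N(z\Z^{g-1}+\Z^{g-1})
\end{equation*}
in $X^{tor}$ (\cite{AMRT}).
The two limits are its origin and the torsion point $P=za+b$.
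In the rational Pontryagin ring of $0$-cycles on an abelian variety,
$[P]-[0]$ is nilpotent \cite{Bl} and $[P]$ has finite order, so $[P]=[0]$.
This proves the claim.

The groups $W(I)$ and $\Sp(V'')$ together act transitively on the lines in $V$.
Indeed, $W(I)$ moves any line of $V'$ out of $V'$,
the group $\Sp(V'')$ moves any line outside $V'$ out of $I^{\perp}$,
and $W(I)$ is transitive on the lines outside $I^{\perp}$.
Since $G_{0}$ contains the transvections along $I$, it contains all transvections.
Hence $G_{0}=\Sp(V)$.
\end{proof}

\begin{corollary}\label{cor: small factors}
If every simple factor of $A_{z}$, $z\in \D(V')$, has dimension at most $5$,
then $F(z, o)=F(o)$ for all $F\in \mathcal{F}(V)$.
\end{corollary}

\begin{proof}
First, an $\Sp_{2h}(\Z)$-invariant Chow function in genus $h\leq 5$ is constant.
Indeed, it is a functional on $\CH_{0}(X)_{\Q}$ invariant under $\Sp_{2h}(\Z/N)$,
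for an equivariant smooth projective model $X$ of some principal level $N$.
So it factors through the rational Chow group of the quotient (\cite{Fu} Example 1.7.6).
This quotient is birational to $\mathcal{A}_{h}$, which is unirational for $h\leq 5$
(classically for $h\leq 3$, and by \cite{Cl}, \cite{Do} for $h=4, 5$).
Thus the functional is a multiple of the degree.

Now split $V'=V_{1}\oplus \cdots \oplus V_{r}$ and $z=(z_{1}, \dots, z_{r})$ according to the simple factors.
By Proposition \ref{prop: invariance}, the Chow function
$y\mapsto F(o, \dots, o, y, z_{i+1}, \dots, z_{r}, o)$ on $\D(V_{i})$ is $\Sp(V_{i})$-invariant.
So we can replace $z_{1}, \dots, z_{r}$ by $o$ one at a time.
\end{proof}

\subsection{Proof of Theorem \ref{thm: boundary}}

In the Siegel case, a boundary point which is not a $0$-dimensional cusp is given by a splitting $V=V'\oplus V''$,
a point $z\in \D(V')$ and a $0$-dimensional cusp of $\D(V'')$.
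Its translate by $\gamma^{-1}$ is given by the translated data, on which $F$ takes the value $(\gamma F)(z, o)$.
So (1) follows from Proposition \ref{prop: invariance} and Lemma \ref{lem: integral} by pushforward to $X^{bb}$.
Likewise (2) follows from Corollary \ref{cor: small factors}.

In the orthogonal case we reduce to Siegel $3$-folds as in \cite{Ma2}.
A rational isotropic plane lies in a rational subspace of signature $(2, 3)$, whose spin group is $\Sp_{4}$.
Hence each $1$-dimensional cusp of $X^{bb}$ is the image of a boundary curve of a Siegel modular $3$-fold
under a morphism of Baily-Borel compactifications.
By (2), every boundary point is equivalent to a $0$-dimensional cusp, and these are all equivalent by \cite{Ma2}.
\qed

\section{Products of modular curves}\label{sec: product}

From now on we fix an imaginary quadratic field $K\subset \C$.
Let $T$ be the torus over $\Q$ of elements of $K$ of norm $1$,
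and let $[T]=T(\Q)\backslash T(\A)$, a profinite group.
We view $K$ as a symplectic plane over $\Q$ and write $\SL_{2}=\Sp(K)$ and $\HH=\D(K)$,
with the sign chosen so that the complex structure of $K_{\R}=\C$ is a point $x_{0}\in \HH$.
The stabilizer of $x_{0}$ in $\SL_{2}$ is $T$.
In this section we prove the following.

\begin{proposition}\label{prop: trace}
Let $F$ be a Chow function on $\HH\times \HH$ such that $F(z, o)=F(o, z)=0$ for all $z\in \HH$. Then
\begin{equation*}
\int_{[T]} ((t, t)F)(x_{0}, x_{0})\, dt = 0.
\end{equation*}
\end{proposition}

\subsection{Special cycles}\label{ssec: special}

Let $L={\rm End}_{\Q}(K)$ with the quadratic form $\det$. It is split of signature $(2, 2)$, and
\begin{equation*}
\tilde{H}={\rm GSpin}(L)=\{ (h_{1}, h_{2})\in \GL_{2}\times \GL_{2} \: | \: \det h_{1}=\det h_{2} \}
\end{equation*}
acts by $y\mapsto h_{1}yh_{2}^{-1}$.
The Shimura variety $M_{N}$ of $\tilde{H}$ of principal level $N\geq 3$ is a disjoint union of copies of $Y(N)\times Y(N)$.
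It is open and closed in the square of the Shimura variety of $\GL_{2}$ of level $N$.

Let $\varphi$ be a Schwartz function on $L(\A)^{2}$ invariant under the level subgroup.
For each positive semidefinite rational $2\times 2$ matrix $\beta$,
Kudla \cite{Ku} defines a class $Z(\beta, \varphi)\in \CH^{2}(M_{N})_{\C}$.
If $\beta$ is singular, it is divisible by the tautological divisor class.
That class is torsion on $Y(N)\times Y(N)$, so $Z(\beta, \varphi)=0$.
If $\beta>0$, let $\Omega_{\beta}\subset L^{2}$ be the variety of pairs with Gram matrix $\beta$.
The restriction of $Z(\beta, \varphi)$ to the neutral component is
\begin{equation}\label{eqn: special cycle}
\sum_{y\in \Gamma(N)^{2}\backslash \Omega_{\beta}(\Q)} \varphi(y)[z_{y}],
\end{equation}
where $z_{y}=(z_{1}, z_{2})$ is the unique point with $y_{1}z_{2}=y_{2}z_{2}=z_{1}$ (\cite{Ku} \S 5).

We use four known results.
\begin{itemize}
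\item[(a)] (\cite{Zh}, \cite{YZZ}, \cite{BR})
For each linear functional $\lambda$ on $\CH^{2}(M_{N})_{\C}$, the series
$\theta_{\lambda}(\varphi)=\sum_{\beta}\lambda(Z(\beta, \varphi))q^{\beta}$
is a holomorphic Siegel modular form of genus $2$ and weight $2$.
The map $\varphi\mapsto \theta_{\lambda}(\varphi)$ is equivariant for the Weil representation of $\Sp_{4}(\A)$.
\item[(b)] (\cite{Ral})
Let $\varphi_{p}$ be the characteristic function of the square of a unimodular lattice in $L(\Q_{p})$, with $p$ odd.
Each spherical Hecke operator of $\Sp_{4}(\Q_{p})$ acts on $\varphi_{p}$
as the Hecke operator of ${\rm SO}(L)(\Q_{p})$ corresponding to it under ${\rm SO}_{4}(\C)\subset {\rm SO}_{5}(\C)$.
\item[(c)] (\cite{KR} Theorem 7.2.5, see also \cite{KRS})
Let $\sigma$ be a cuspidal automorphic representation of $\Sp_{4}$
whose partial standard $L$-function has a pole at $s=1$.
Then $\sigma$ has a nonzero theta lift to ${\rm O}(L')$
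for some $4$-dimensional quadratic space $L'$ over $\Q$ of square discriminant.
\item[(d)] (\cite{SZ} Theorem 1.10 and \S 7)
At any place $v$, no irreducible representation of $\Sp_{4}(\Q_{v})$ is a quotient of the Weil representations
of both a split and an anisotropic $4$-dimensional quadratic space.
\end{itemize}

\begin{lemma}\label{lem: special zero}
We have $Z(\beta, \varphi)=0$ in $\CH^{2}(M_{N})_{\C}$ for all $\beta$ and $\varphi$.
\end{lemma}

\begin{proof}
The group $\CH^{2}(Y(N)\times Y(N))$ is a quotient of ${\rm Pic}(Y(N))^{\otimes 2}$,
and ${\rm Pic}(Y(N))$ is a quotient of the Jacobian of $X(N)$.
So, outside a finite set $S$ of primes, the spherical Hecke algebra of $\tilde{H}$ acts diagonalizably on $\CH^{2}(M_{N})_{\C}$.
Its systems of eigenvalues are those of $\pi_{1}\otimes \pi_{2}$,
where $\pi_{1}, \pi_{2}$ are unitary cuspidal representations of $\GL_{2}$ of weight $2$.
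We enlarge $S$ so that $\varphi_{p}$ is as in (b) for $p\notin S$.

Suppose that some $Z(\beta, \varphi)$ is nonzero.
Then $\theta_{\lambda}(\varphi)\neq 0$ for a Hecke eigenfunctional $\lambda$.
By (a) this is a cusp form, because the singular coefficients of all its translates vanish.
Let $\sigma$ be an irreducible summand of the automorphic representation it generates.
By (b),
\begin{equation*}
L^{S}(s, \sigma)=\zeta^{S}(s)L^{S}(s, \pi_{1}\times \pi_{2})
\end{equation*}
for some $\pi_{1}, \pi_{2}$ as above.
The second factor has no zero at $s=1$ \cite{Shd}, so $L^{S}(s, \sigma)$ has a pole there.
Let $L'$ be given by (c).
After replacing $L'$ by its negative if necessary, every $\sigma_{v}$ is a quotient of the Weil representation of $L'(\Q_{v})$.

By (a), $\sigma_{p}$ is also a quotient of the Weil representation of the split space $L(\Q_{p})$, for every prime $p$.
The component $\sigma_{\infty}$ is the lowest weight module of scalar weight $2$.
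It is the direct summand generated by the Gaussian in the Weil representation of signature $(4, 0)$.
Thus, by (d), $L'$ is split at every prime and definite at infinity.
But $L'$ is similar to the norm form of a quaternion algebra over $\Q$, which cannot ramify at exactly one place.
\end{proof}

\subsection{Proof of Proposition \ref{prop: trace}}

Let $H=\SL_{2}\times \SL_{2}$. Take $\alpha\in K-\Q$ and let $y=(1, \alpha)\in L^{2}$, with Gram matrix $\beta>0$.
Then $z_{y}=(x_{0}, x_{0})$, the stabilizer of $y$ in $H$ is the diagonal copy of $T$, and $\Omega_{\beta}\simeq H/T$.
Let $\mathcal{K}\subset H(\A)$ be a principal congruence subgroup of level $\geq 3$ fixing $F$,
and let $\Gamma=\mathcal{K}\cap H(\Q)$.
Since $T$ is connected, $\mathcal{K}y$ is compact and open in $\Omega_{\beta}(\A)$.
Choose $\varphi$ whose restriction to $\Omega_{\beta}(\A)$ is the characteristic function of $\mathcal{K}y$.

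By assumption $F$ vanishes on the boundary of $X(N)\times X(N)$,
so it factors through $\CH^{2}(Y(N)\times Y(N))$ for $N$ sufficiently divisible.
Lemma \ref{lem: special zero} and \eqref{eqn: special cycle} give
\begin{equation}\label{eqn: orbit sum}
\sum_{y'\in \Gamma\backslash (\Omega_{\beta}(\Q)\cap \mathcal{K}y)}F(z_{y'})=0.
\end{equation}
The map $H^{1}(\Q, T)\to \prod_{p}H^{1}(\Q_{p}, T)$ is injective, by the Hasse norm theorem and the product formula.
Hence each $y'$ in this sum has the form $\gamma y$ with $\gamma\in H(\Q)$,
and $\gamma\in \mathcal{K}\cdot (t, t)$ for some $t\in T(\A)$.
By strong approximation for $H$, the assignment $y'\mapsto t$ is a bijection
from the index set to $T(\A)/T(\Q)(\mathcal{K}\cap T(\A))$.
Moreover
\begin{equation*}
F(z_{y'})=(\gamma^{-1}F)(x_{0}, x_{0})=((t, t)^{-1}F)(x_{0}, x_{0}).
\end{equation*}
So the left side of \eqref{eqn: orbit sum} is a positive multiple of the integral in question.
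\qed

\section{Definite unitary groups}\label{sec: unitary}

This section involves no algebraic cycles.
Let $V$ be a positive-definite Hermitian space of dimension $g$ over $K$.
For a $K$-subspace $V_{1}\subset V$ and $t\in T$,
let $t_{V_{1}}\in \UU(V)$ be the element acting by the scalar $t$ on $V_{1}$ and trivially on $V_{1}^{\perp}$.
Groups act on functions by right translation, and a function is \textit{smooth} if it is fixed by an open subgroup.
All adelic quotients below are compact, so the spaces of smooth functions on them are semisimple.

\begin{proposition}\label{prop: period}
Let $g\geq 7$. Let $\mathcal{V}$ be a $\UU(V)(\A)$-stable space of smooth functions on $\UU(V)(\Q)\backslash \UU(V)(\A)$.
Suppose that
\begin{equation}\label{eqn: period}
\int_{[T]}f(t_{V_{1}})\, dt=0
\end{equation}
for all $f\in \mathcal{V}$ and all subspaces $V_{1}$ of dimension $3$.
Then $f(s)=f(1)$ for all $f\in \mathcal{V}$ and $s\in \SU(V)(\A)$.
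\end{proposition}

\subsection{Ratner's theorem}

Write $n(b)=\left( \begin{smallmatrix} 1 & b \\ 0 & 1 \end{smallmatrix} \right)$.
We use the following case of the $p$-adic Ratner theorem \cite{Rat}; see \cite{CV} \S 2 and \cite{Sh}.

\begin{theorem}\label{thm: Ratner}
Let $\Gamma_{1}, \dots, \Gamma_{r}$ be cocompact lattices in $\SL_{2}(\Q_{p})$.
Suppose that $n(b)\Gamma_{i}n(b)^{-1}$ is not commensurable with $\Gamma_{j}$ for any $i\neq j$ and $b\in \Q_{p}$.
Then, for every continuous function $\Psi$ on $\prod_{i}\Gamma_{i}\backslash \SL_{2}(\Q_{p})$,
the mean of $\Psi(n(b), \dots, n(b))$ over $|b|\leq p^{m}$ converges to the Haar mean of $\Psi$ as $m\to \infty$.
\end{theorem}

Taking differences, we get the same limit for the means over $|b|=p^{m}$.

\subsection{Proof of Proposition \ref{prop: period}}

Choose distinct primes $q_{1}, q_{2}, q_{3}$ inert in $K$.
For $a=1, 2, 3$, let $B_{a}$ be the quaternion algebra ramified at $q_{a}$ and $\infty$.
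It contains $K$, and the reduced norm makes it a positive-definite Hermitian plane $W_{a}$ over $K$.
Positive-definite Hermitian spaces are classified by dimension and determinant.
Since $g\geq 7$, we can therefore embed the orthogonal sum $W_{1}\oplus W_{2}\oplus W_{3}$ in $V$.

We assume that the conclusion fails and derive a contradiction.
Fix a prime $\ell$ split in $K$, so that $\SU(V)(\Q_{\ell})\simeq \SL_{g}(\Q_{\ell})$.

\begin{step}\label{step1}
There are $f\in \mathcal{V}$ and $u_{a}\in \SU(W_{a})(\Q_{\ell})$ such that
$(\partial f)(1)\neq 0$, where $\partial=(u_{1}-1)(u_{2}-1)(u_{3}-1)$.
\end{step}

\begin{proof}
If $\SL_{g}(\Q_{\ell})$ acted trivially on $\mathcal{V}$, the conclusion would hold by strong approximation.
So $\mathcal{V}$ has an irreducible summand with no nonzero $\SL_{g}(\Q_{\ell})$-fixed vector.
It has no nonzero $\SU(W_{a})(\Q_{\ell})$-fixed vector either,
because every proper open subgroup of $\SL_{g}(\Q_{\ell})$ is compact.
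Starting from any nonzero $f$ in it, we can choose $u_{3}, u_{2}, u_{1}$ in turn so that $\partial f\neq 0$.
By weak approximation, $\partial f$ is nonzero at some $h$ with trivial $\ell$-component.
We replace $f$ by $hf$.
\end{proof}

We pass to the similitude groups $G_{a}={\rm GU}(W_{a})=(B_{a}^{\times}\times K^{\times})/\Q^{\times}$,
with center $Z=K^{\times}$ and derived group $\SU(W_{a})=B_{a}^{1}$.
Fix a line $l_{a}\subset W_{a}$ and embed $T$ in $G_{a}$ by $t\mapsto t_{l_{a}}$.
Modulo the center, $T$ is then the torus $K^{\times}/\Q^{\times}$ for an embedding $K\subset B_{a}$.
Let $\eta_{a}\colon G_{a}(\A)\to \{ \pm 1\}$ be the multiplier composed with the quadratic character of $K$.
Every positive rational number is a multiplier of $G_{a}(\Q)$, so the kernel of $\eta_{a}$ is
\begin{equation*}
G_{a}^{+}=G_{a}(\Q)\cdot Z(\A)\cdot \UU(W_{a})(\A).
\end{equation*}

\begin{step}\label{step2}
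There are infinite-dimensional irreducible spaces $\tau_{a}$ of smooth functions on $G_{a}(\Q)\backslash G_{a}(\A)$
such that, with $\Pi_{a}=\tau_{a}+\eta_{a}\tau_{a}$,
\begin{equation}\label{eqn: triple}
\int_{[T]}f_{1}(t)f_{2}(t)f_{3}(t)\, dt=0 \qquad \textrm{for all } f_{a}\in \Pi_{a}.
\end{equation}
\end{step}

\begin{proof}
We may assume that the function $f$ of Step \ref{step1} is an eigenvector for the center of $\prod_{a}\UU(W_{a})(\A)$.
Extend its character to a finite order character $\omega$ of $(Z(\Q)\backslash Z(\A))^{3}$.
Define $\tilde{f}$ on $\prod_{a}G_{a}^{+}$ by
\begin{equation*}
\tilde{f}(\gamma zh)=\omega(z)f(h),
\end{equation*}
with $\gamma$ rational, $z$ central and $h$ unitary, and extend it by zero to $\prod_{a}G_{a}(\A)$.
This is well-defined: if $\gamma_{a}z_{a}$ is unitary,
the multiplier of $\gamma_{a}$ is a norm from $K$ by Hasse's theorem,
so we can rescale by $K^{\times}$ to make both $\gamma_{a}$ and $z_{a}$ unitary.

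Let $\tilde{\mathcal{V}}$ be the span of the translates of $\tilde{f}$.
The integral over the diagonal $[T]$ vanishes on $\tilde{\mathcal{V}}$.
Indeed, the translate by an element outside $\prod_{a}G_{a}^{+}$ vanishes on $T(\A)$, while
\begin{equation*}
\tilde{f}((t, t, t)\gamma zh)=\omega(z)f(t_{V_{1}}h), \qquad
V_{1}=\gamma_{1}^{-1}l_{1}\oplus \gamma_{2}^{-1}l_{2}\oplus \gamma_{3}^{-1}l_{3},
\end{equation*}
has integral zero by \eqref{eqn: period}.

By multiplicity one for $B_{a}^{\times}$ \cite{JL},
$\tilde{\mathcal{V}}$ is a sum of spaces $\tau_{1}\otimes \tau_{2}\otimes \tau_{3}$ with $\tau_{a}$ irreducible.
We choose one on which $\partial\neq 0$. Then no $\tau_{a}$ is a character, so each is infinite-dimensional.
Each translate of $\tilde{f}$ is supported on one coset of $\prod_{a}G_{a}^{+}$,
so $\tilde{\mathcal{V}}$ is stable under multiplication by each $\eta_{a}$.
Thus it contains $\Pi_{1}\otimes \Pi_{2}\otimes \Pi_{3}$.
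\end{proof}

By strong approximation we have, for every prime $q\neq q_{a}$,
\begin{equation}\label{eqn: no invariant}
\Pi_{a} \textrm{ has no nonzero vector fixed by } B_{a}^{1}(\Q_{q})\simeq \SL_{2}(\Q_{q}).
\end{equation}
Let $T^{0}=\prod_{q}T^{0}_{q}$ be the maximal compact subgroup of $T(\A)$.

\begin{step}\label{step3}
There are nonzero $f_{a}\in \Pi_{a}$, supported on $G_{a}^{+}$,
on which $T^{0}$ acts by characters $\nu_{a}$ with $\nu_{1}\nu_{2}\nu_{3}=1$.
\end{step}

\begin{proof}
If $q\neq q_{a}$, the $q$-component of $\tau_{a}$ is an infinite-dimensional representation of $\GL_{2}(\Q_{q})$.
All but finitely many characters of the infinite group $T^{0}_{q}$ occur in it.
This follows from the Kirillov model if $q$ splits in $K$.
Otherwise, by \cite{Tu}, \cite{Sa}, the missing characters are those occurring in
the finite-dimensional Jacquet-Langlands transfer, if there is one.
At each $q$ this applies to at least two indices $a$, so we can choose three occurring characters with product $1$.
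At almost all $q$ we take the spherical vectors.
This gives eigenvectors $f_{a}$ with $\nu_{1}\nu_{2}\nu_{3}=1$.
Replacing $f_{a}$ by one of $(1\pm \eta_{a})f_{a}$, we may assume that it is supported on one coset of $G_{a}^{+}$.

It remains to correct the cosets.
Let $q$ be a large inert prime.
Then $f_{a}$ is fixed by a group $\mathcal{K}\simeq \GL_{2}(\Z_{q})$,
and $T^{0}_{q}$ fixes the corresponding vertex of the Bruhat-Tits tree.
It permutes the $q+1$ neighbors simply transitively through a cyclic quotient.
Let $k\in \GL_{2}(\Q_{q})$ move the vertex to a neighbor. Then $\eta_{a}(k)=-1$.
The $\mathcal{K}$-module generated by $kf_{a}$ is a quotient of the permutation module on the neighbors,
which is the sum of the trivial and the irreducible Steinberg representation.
The Steinberg part survives, since otherwise $kf_{a}$ would be fixed by both $\mathcal{K}$ and $k\mathcal{K}k^{-1}$,
contrary to \eqref{eqn: no invariant}.
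So, for every nontrivial character $\nu$ of the cyclic quotient, the $\nu$-component of $kf_{a}$ is nonzero.
It is supported on the other coset, and its character is $\nu_{a}\nu$.

Take $\nu$ of order $q+1$.
Using $(\nu, \nu^{-1})$ we can switch the cosets of any two $f_{a}$,
and using $(\nu, \nu, \nu^{-2})$ those of all three, without changing the product of the characters.
Two such primes suffice to correct any pattern.
\end{proof}

Let $U\subset T^{0}$ be an open subgroup on which all $\nu_{a}$ are trivial.
The $f_{a}$ take finitely many values. Let $k_{0}\subset \C$ be the field they generate.
We choose a large prime $p$ split in $K$, so that the following hold.
\begin{itemize}
\item $p\geq 5$, $U=U^{p}\times T^{0}_{p}$, and $p$ does not divide the order of $[T]/U$.
\item $p$ is unramified in the number field $k_{0}\cap \overline{\Q}$.
\item $B_{a}\otimes \Q_{p}\simeq M_{2}(\Q_{p})$ in such a way that $K$ is diagonal and $f_{a}$ is fixed by $\GL_{2}(\Z_{p})$.
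\end{itemize}
We identify $T(\Q_{p})=\Q_{p}^{\times}$ and normalize these isomorphisms so that $t\, n(b)\, t^{-1}=n(tb)$.
Then
\begin{equation*}
[T]/U^{p}=\Delta\times (1+p\Z_{p})
\end{equation*}
with $\Delta$ finite of order prime to $p$.
Write $T^{0,p}=\prod_{q\neq p}T^{0}_{q}$.
The group $\Delta_{0}=T^{0,p}/U^{p}$ injects into $\Delta$.
We extend $\nu_{a}|_{\Delta_{0}}$ to characters $\delta_{a}$ of $\Delta$ with $\delta_{1}\delta_{2}\delta_{3}=1$.
We say that a character of $[T]$ \textit{occurs} in $\Pi_{a}$ if it is the restriction of an element of $\Pi_{a}$.

\begin{step}\label{step4}
For all large $m$, the character $\delta_{a}\times \varepsilon$ occurs in $\Pi_{a}$
for every character $\varepsilon$ of $1+p\Z_{p}$ of order $p^{m-1}$.
\end{step}

\begin{proof}
We drop the index $a$. Put
\begin{equation*}
f'=f-\frac{1}{p}\sum_{b\in p^{-1}\Z_{p}/\Z_{p}}n(b)f.
\end{equation*}
This is nonzero by \eqref{eqn: no invariant}.
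It is supported on $G^{+}$, has $T^{0}$-character $\nu$, takes values in $k_{0}$, is fixed by $n(\Z_{p})$, and satisfies
\begin{equation}\label{eqn: mean zero}
\sum_{b\in p^{-1}\Z_{p}/\Z_{p}}n(b)f'=0.
\end{equation}

Let $R\subset T(\A)$ be a set of representatives of $\Delta/\Delta_{0}$.
For $c\in R$ define $f_{c}(s)=f'(cs)$ on $\SL_{2}(\Q_{p})$.
It is left invariant under the cocompact lattice $\Gamma_{c}=c_{p}^{-1}\Gamma_{0}c_{p}$,
where $\Gamma_{0}$ is a small enough $p$-arithmetic congruence subgroup of $B^{1}(\Q)$.
By \eqref{eqn: mean zero}, each $f_{c}$ has mean zero.
They are not all zero, because $\UU(W)=T\cdot B^{1}$,
the set $B^{1}(\Q)\SL_{2}(\Q_{p})$ is dense in $B^{1}(\A)$, and $T(\A)=T(\Q)RT^{0}$.

We check the hypothesis of Theorem \ref{thm: Ratner}.
Suppose that $n(b)\Gamma_{c}n(b)^{-1}$ is commensurable with $\Gamma_{c'}$.
Then conjugation by $c'_{p}n(b)c_{p}^{-1}$ commensurates $\Gamma_{0}$, and so preserves its $\Q$-span $B$.
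By the Skolem-Noether theorem it is conjugation by an element of $B^{\times}$, which must be upper triangular.
The upper triangular elements of $B$ form a proper subalgebra containing $K$, hence equal to $K$.
Therefore $c'_{p}/c_{p}\in T(\Q)$.
So $c'/c$ is represented modulo $T(\Q)$ by some $\xi$ with $\xi_{p}=1$.
A power of $\xi$ lies in $T(\Q)U^{p}$, hence in $U^{p}$ by looking at the $p$-component.
Thus $\xi\in T^{0,p}$, and $c=c'$.

The function $\sum_{c\in R}\delta(c)^{-1}f_{c}(s_{c})$ on $\prod_{c}\Gamma_{c}\backslash \SL_{2}(\Q_{p})$ is nonzero,
as its summands are mutually orthogonal.
We apply Theorem \ref{thm: Ratner} to the square of its absolute value.
For every large $m$ we obtain $b$ with $|b|=p^{m}$ and
\begin{equation*}
\sum_{c\in \Delta}\delta(c)^{-1}f'(c\, n(b))\neq 0.
\end{equation*}
Hence the restriction of $n(b)f'$ to $[T]$ has a nonzero Fourier coefficient at some $\delta\times \varepsilon$.
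For $t\in 1+p\Z_{p}$ we have $f'(c\, t\, n(b))=f'(c\, n(tb))$.
Thus $\varepsilon$ is trivial on $1+p^{m}\Z_{p}$, and by \eqref{eqn: mean zero} it is nontrivial on $1+p^{m-1}\Z_{p}$.
So it has order $p^{m-1}$.

By the choice of $p$, the field generated by $k_{0}$ and the values of $\delta$
is linearly disjoint from $\Q(\mu_{p^{\infty}})$.
Conjugating the Fourier coefficient over that field,
we see that it is nonzero for every $\varepsilon$ of this order.
Projecting $n(b)f'$ to its $T(\A)$-eigencomponents proves the assertion.
\end{proof}

Now take $m$ large and $\varepsilon$ of order $p^{m-1}$.
By Step \ref{step4}, the characters
$\delta_{1}\times \varepsilon$, $\delta_{2}\times \varepsilon$, $\delta_{3}\times \varepsilon^{-2}$
occur in $\Pi_{1}$, $\Pi_{2}$, $\Pi_{3}$ respectively.
Their product is trivial, which contradicts \eqref{eqn: triple}.
This proves Proposition \ref{prop: period}.
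\qed

\section{CM points}\label{sec: CM}

\subsection{Powers of a CM elliptic curve}

We return to a symplectic space $V$ of dimension $2g$.

\begin{proposition}\label{prop: CM}
Let $g\geq 7$, and let $x\in \D(V)$ be a point with $A_{x}$ isogenous to $E^{g}$,
where $E$ has complex multiplication by $K$.
Then $F(x)=F(o)$ for all $F\in \mathcal{F}(V)$.
\end{proposition}

The center $K$ of ${\rm End}(A_{x})_{\Q}$ makes $V$ a positive-definite Hermitian space of dimension $g$,
and $\UU(V)$ is the stabilizer of $x$ in $\Sp(V)$.
Each orthogonal basis of $V$ over $K$ gives embeddings $\SL_{2}^{g}\subset \Sp(V)$ and $\HH^{g}\subset \D(V)$,
with $x=(x_{0}, \dots, x_{0})$.
Let $\mathcal{F}_{0}\subset \mathcal{F}(V)$ be the $\Sp(V)(\A)$-stable subspace defined by $F(o)=0$.
We must show that $F(x)=0$ for $F\in \mathcal{F}_{0}$.
By Corollary \ref{cor: small factors}, every $F\in \mathcal{F}_{0}$ satisfies
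\begin{equation}\label{eqn: vanish}
F(z_{1}, \dots, z_{g})=0 \quad \textrm{if some } z_{i} \textrm{ is } o.
\end{equation}

\begin{lemma}\label{lem: SU}
We have $(sF)(x)=F(x)$ for all $F\in \mathcal{F}_{0}$ and $s\in \SU(V)(\A)$.
\end{lemma}

\begin{proof}
The functions $h\mapsto (hF)(x)$, for $F\in \mathcal{F}_{0}$,
form a stable space $\mathcal{V}$ of smooth functions on $\UU(V)(\Q)\backslash \UU(V)(\A)$.
Given $V_{1}$ of dimension $3$, choose an orthogonal basis of $V$ whose first three vectors span $V_{1}$.
By \eqref{eqn: vanish}, Proposition \ref{prop: trace} applies to the Chow function
\begin{equation*}
(z_{1}, z_{2})\mapsto F(z_{1}, z_{2}, z_{2}, x_{0}, \dots, x_{0}).
\end{equation*}
The element $(t, t)$ maps to $t_{V_{1}}$, so we obtain \eqref{eqn: period}.
Now apply Proposition \ref{prop: period}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: CM}]
Let $F\in \mathcal{F}_{0}$, coming from the level $\Gamma$.
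Fix an orthogonal basis, an integer $N\geq 3$ with $\Gamma(N)^{g}\subset \Gamma$,
and an odd prime $p\nmid N$ inert in $K$.
Here the integral structure of $\SL_{2}$ is given by $\mathcal{O}_{K}$, so that $T(\Q_{p})\subset \SL_{2}(\Z_{p})$.
Let $v_{0}, v_{1}, \dots$ be a geodesic ray in the tree of $\SL_{2}(\Q_{p})$,
starting at the vertex fixed by $\SL_{2}(\Z_{p})$.
We identify $\SL_{2}(\Q_{p})/\SL_{2}(\Z_{p})$ with the set of vertices at even distance from $v_{0}$, and put
\begin{equation*}
\phi(h_{1}v_{0}, h_{2}v_{0})=((h_{1}, h_{2}, 1, \dots, 1)F)(x).
\end{equation*}

For $t_{1}, t_{2}\in T(\Q_{p})$, the element $(t_{1}, t_{2}, (t_{1}t_{2})^{-1}, 1, \dots, 1)$ lies in $\SU(V)(\Q_{p})$,
and its third entry fixes $F$.
By Lemma \ref{lem: SU}, $\phi$ is therefore $T(\Q_{p})$-invariant in each variable separately.

Let $\mathsf{H}$ be the Hecke operator which sums over the vertices at distance $2$.
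On the Jacobian of $X(N)$ its eigenvalues have the form $|a_{p}|^{2}-p-1$,
where $a_{p}$ is the $p$-th coefficient of a newform of weight $2$.
By the bound $|a_{p}|\leq 2\sqrt{p}$, its minimal polynomial $\mu$ has all roots in $[-p-1, 3p-1]$.
The operator $\mu(\mathsf{H})$ kills every Chow function of level $N$ on $\HH$ which vanishes at $o$.
By \eqref{eqn: vanish}, this applies to $F(z_{1}, z_{2}, x_{0}, \dots, x_{0})$
as a function of $z_{1}$, as a function of $z_{2}$, and on the diagonal $z_{1}=z_{2}$.
Hence, for every even vertex $w$, each of the functions
\begin{equation*}
v\mapsto \phi(v, w), \qquad v\mapsto \phi(w, v), \qquad v\mapsto \phi(v, v)
\end{equation*}
is $T(\Q_{p})$-invariant and killed by $\mu(\mathsf{H})$.

The group $(K\otimes \Q_{p})^{\times}/\Q_{p}^{\times}$ acts simply transitively on the ends of the tree.
The stabilizer of $v_{1}$ is its pro-$p$ part, which lies in the image of $T(\Q_{p})$ because $p$ is odd.
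So, on the branch through $v_{1}$, a $T(\Q_{p})$-invariant function $\psi$ depends only on the distance from $v_{0}$.
Therefore
\begin{equation*}
(\mathsf{H}\psi)(v_{2n})=p^{2}\psi(v_{2n+2})+(p-1)\psi(v_{2n})+\psi(v_{2n-2}), \qquad n\geq 1.
\end{equation*}
If also $\mu(\mathsf{H})\psi=0$, the sequence $(\psi(v_{2n}))_{n\geq 0}$ lies in the space $\mathcal{E}$
of solutions of the linear recurrence with characteristic polynomial
\begin{equation*}
s^{\deg \mu}\, \mu(p^{2}s+p-1+s^{-1}).
\end{equation*}
Its roots are nonzero and satisfy $ps+(ps)^{-1}\in [-2, 2]$.
So $\mathcal{E}$ is spanned by sequences $n^{j}s^{n}$ with $|s|=p^{-1}$.

The double sequence $\phi(v_{2m}, v_{2n})$ lies in $\mathcal{E}\otimes \mathcal{E}$.
Its diagonal $\phi(v_{2n}, v_{2n})$ is thus a combination of sequences $n^{j}s^{n}$ with $|s|=p^{-2}$.
But the diagonal also lies in $\mathcal{E}$.
By linear independence of these sequences it vanishes identically.
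Taking $n=0$ gives $F(x)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $V=\Lambda_{\Q}$ and let $y\in \D(V)$ be a lift of $P$.
If $g=7$, the theorem follows from Proposition \ref{prop: CM} and Lemma \ref{lem: integral}.
Otherwise, the subvariety isogenous to $E^{7}$ gives a splitting $V=V'\oplus V''$ with $\dim V''=14$,
and $y=(z, x)$ with $A_{x}$ isogenous to $E^{7}$.
Applying Proposition \ref{prop: CM} to the Chow function $F(z, \cdot\,)$ on $\D(V'')$, we get
\begin{equation*}
F(y)=F(z, o) \qquad \textrm{for all } F\in \mathcal{F}(V).
\end{equation*}
By Proposition \ref{prop: invariance}, for every $\gamma\in \Sp(V)$ we have
\begin{equation*}
F(\gamma y)=(\gamma^{-1}F)(y)=(\gamma^{-1}F)(z, o)=F(z, o)=F(y).
\end{equation*}
If the simple factors of $A_{z}$ have dimension at most $5$, then $F(y)=F(o)$ by Corollary \ref{cor: small factors}.
Both assertions now follow from Lemma \ref{lem: integral}.
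\qed

\begin{proof}[Proof of Corollary \ref{cor: dense}]
Write $g-7=5k+r$ with $0\leq r\leq 4$.
Consider in $\D(V)$ the product of $k$ Siegel domains of genus $5$, one of genus $r$,
and a point isogenous to $E^{7}$.
Its dimension $15k+r(r+1)/2$ is positive and at least $3g-24$.
The images in $Y$ of its $\Sp(V)$-translates are special subvarieties,
and all their points have class $o$ by Theorem \ref{main}.
Their union is dense because $\Sp(V)$ is dense in $\Sp(V_{\R})$.
\end{proof}

\subsection{Remarks on the hypotheses}\label{ssec: remarks}

\begin{remark}
Theorem \ref{main} (1) cannot hold for all points of $Y$ if $X^{tor}$ is smooth and has a nonzero canonical form $\omega$.
Otherwise the two projections of every Hecke correspondence would induce the same map on $\CH_{0}$,
and hence the same pullback of $\omega$ (\cite{Ro1}).
Then $\omega$ would lift to an $\Sp(V_{\R})$-invariant holomorphic form on $\D$, and no such form exists.
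\end{remark}

\begin{remark}
The exponent $7$ is used only to embed three Hermitian planes in $V$, and we do not claim that it is optimal.
The bound $5$ is used only through the unirationality of $\mathcal{A}_{h}$.
To remove it from Theorem \ref{main} (2), and to obtain Theorem \ref{thm: boundary} (2) in every genus,
it would suffice to show that every $\Sp_{2h}(\Q)$-invariant Chow function is constant.
The Bloch-Beilinson conjectures predict this, but we cannot prove it for $h\geq 6$.
Our method also says nothing about interior CM points with no elliptic factor.
\end{remark}

\end{document}
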